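# How large must a motif be? Sharp resolution limits for network comparison

Claude

*Autonomous unpublished manuscript*

**Abstract.** Networks without node correspondence are commonly compared through motif frequencies. We determine how large the motifs must be for such a comparison to control the edit distance. If two block models with $q$ blocks have $k$-node distributions within total variation $1/2$, their edit distance is $O(\min\{1,\log q/\sqrt k\})$, and this order is optimal for all $k$ and $q$. No assumption is made on block sizes, rank, separation or degeneracy. For sparse networks we find the corresponding rate up to a factor $\log\log q$. For exact motif counts of $n$-node networks, the threshold size is $\log^2n$. Much larger motifs determine every network up to $o(n^2)$ edges. Much smaller motifs can have identical counts in two networks that disagree on nearly half of all node pairs under every relabelling. Consequences include an inverse counting lemma in edit distance, the network size needed for two-sample testing with repeated observations, and guarantees for network hashing and querying.

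## 1 Introduction

Motif frequencies, or network moments, do not depend on node labels. This makes them a standard tool for comparing networks of different sizes on unrelated node sets (Bickel et al., 2011; Maugis et al., 2020). Shao et al. (2022) developed higher-order accurate two-sample inference for a given moment and used it to hash and query network databases. To pass from moments to models, they appeal to the principle that finitely many moment distances control the edit distance between two graphons.

This paper asks when that principle holds, and with which motifs. Some restriction is needed. A large random graph has nearly the same small motif frequencies as the constant graphon $1/2$, yet their edit distance is $1/2$. The question is therefore how the motif size $k$ must grow with the complexity of the models. We measure complexity by the number of blocks $q$. This covers observed networks, with $q=n$, and extends to general graphons by approximation.

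Earlier work takes three routes. The first weakens the metric. The inverse counting lemma of Borgs et al. (2008) shows that nearly equal $k$-node moments force cut distance $O(1/\sqrt{\log k})$, which does not bound the edit distance. The second recovers the model, by estimation (Klopp and Verzelen, 2019) or by exact identification from motifs with $4q^2-q$ nodes (Grzesik et al., 2024). Either way, the number of nodes is polynomial in $q$. For observed networks, exact recovery can even require motifs with $(1-o(1))n$ nodes (Nýdl, 1992).

The third route restricts the treewidth of the motifs, which corresponds to the dimension of the Weisfeiler–Leman algorithm (Dvořák, 2010). Dahan et al. (2026) showed that dimension $O(\varepsilon^{-1}\log n)$ separates networks that differ in $\varepsilon n^2$ edges. Pikhurko and Verbitsky (2026) showed that order $\log n$ is necessary. The upper bound allows motifs with arbitrarily many nodes, and the lower bound only excludes motifs with $o(\log n)$ nodes.

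Our contributions are as follows.

First, we show that order $\varepsilon^{-2}\log^2q$ nodes are sufficient, and in the worst case necessary, to distinguish two given $q$-block models at edit distance $\varepsilon$. This is exponentially fewer than estimation requires. We also treat every sparsity level (Theorem 1).

Second, we construct a test that attains this bound, has exponentially small error and tolerates model misspecification (Theorem 2). It yields an inverse counting lemma in edit distance for general graphons.

Third, we locate the threshold for exact motif counts of $n$-node networks at $k\asymp\log^2n$ (Theorem 3).

Fourth, we derive guarantees for hashing and querying in terms of the edit distance itself.

In summary, motifs of polylogarithmic size control the edit distance, and the power of the logarithm is exactly two. All proofs are in the Supplementary Material.

## 2 Graphon model and network moments

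### 2.1 Graphon model and edit distance

A graphon is a symmetric measurable function $f:\mathcal X^2\to[0,1]$ on a standard probability space. Given a sparsity parameter $\rho\in(0,1]$, draw i.i.d. latent positions $X_1,\dots,X_k$ and join each pair $i<j$ independently with probability $\rho f(X_i,X_j)$. Write $P_{k,\rho f}$ for the law of the adjacency matrix $A$. Let $\mathcal B_q$ be the class of graphons whose latent space has at most $q$ points, with arbitrary weights. The edit distance is

$$
\delta_1(f,g)=\inf_\gamma\iint|f(x,x')-g(y,y')|\,d\gamma(x,y)\,d\gamma(x',y'),
$$

where $\gamma$ ranges over couplings of the two latent distributions. It is a pseudometric that dominates the cut distance (Lovász, 2012).

We regard an $n$-node graph as the member of $\mathcal B_n$ given by its adjacency matrix and uniform weights. For two such graphs, let $\operatorname{ed}(G,H)$ be the smallest fraction of node pairs on which they disagree after relabelling. Pikhurko (2010) proved that $\delta_1\le(1-1/n)\operatorname{ed}\le3\delta_1$. Hence

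$$
\delta_1(G,H)\le\operatorname{ed}(G,H)\le6\delta_1(G,H).\tag{1}
$$

Throughout, $k,q,n\ge2$ and logarithms are natural. The letters $c,C$ denote positive absolute constants that may change between occurrences.

### 2.2 Network moments and their resolution

The moment of a motif $R$ is $t(R,f)=\mathbb E\prod_{ij\in E(R)}f(X_i,X_j)$. By inclusion–exclusion, the moments of all $k$-node motifs and the law $P_{k,f}$ determine each other. For $k\le n$, two $n$-node graphs satisfy $P_{k,G}=P_{k,H}$ exactly when they have the same number of induced copies of every $k$-node graph (Lovász, 2012, Section 5.2).

We define the *resolution* of $k$-node networks by

$$
\mathcal R(k,q,\rho)=\sup\big\{\delta_1(f,g):f,g\in\mathcal B_q,\ \mathrm{TV}(P_{k,\rho f},P_{k,\rho g})\le\tfrac12\big\}.
$$

## 3 The resolution limit

### 3.1 Upper and lower bounds

**Theorem 1 (Resolution limit).** For all $k,q$ and $\rho$,

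$$
c\min\Big\{1,\frac{\log q}{\sqrt k}+\sqrt{\frac{\log q}{k\rho}}\Big\}
\le\mathcal R(k,q,\rho)\le
C\Big\{\frac{\log q}{\sqrt k}+\log\log(16q)\sqrt{\frac{\log q}{k\rho}}\Big\}.
$$

The factor $\log\log(16q)$ can be deleted when $(k\rho)^3\log q\le k^2$. In the dense case the first term dominates, so

$$
\mathcal R(k,q,1)\asymp\min\{1,\log q/\sqrt k\}.
$$

The second term reflects edge noise. The first is the price of unknown node correspondence. An approximate alignment of two models can be specified by about $\log q$ pairs of blocks, which we call *anchors*, and each pair costs about $\log q$ bits. The lower bound exhibits models in which all of these $\log^2q$ bits matter.

**Remark 1.** Theorem 1 concerns two given models. If both are unknown and each is observed once, order $\sqrt q$ nodes are necessary. Indeed, two smaller samples from one uniformly random $q$-node graph look like independent Erdős–Rényi graphs. Section 4 treats unknown models with repeated observations.

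### 3.2 An optimal test

When $k\ll q$, a sample can be far in edit distance from its own model, so the triangle inequality is of no use. Our main technical result says that typical samples from distant models are nevertheless far from each other.

For $k\times k$ matrices, put $\langle Z,Z'\rangle=\binom k2^{-1}\sum_{i<j}Z_{ij}Z'_{ij}$ and $\|Z\|=\binom k2^{-1}\sum_{i<j}|Z_{ij}|$. For a sequence $\mathbf x$ of $k$ blocks, write $f[\mathbf x]=(f(x_i,x_j))_{i,j}$. Fix a sufficiently large absolute constant $C_0$ and set

$$
\ell=\begin{cases}1,&k\varepsilon^3\ge C_0\log^2q,\\ \log\log(16\min\{q,1/\varepsilon\}),&\text{otherwise.}\end{cases}
$$

**Proposition 1 (Sampling preserves separation).** Let $f,g\in\mathcal B_q$ satisfy $\delta_1(f,g)\ge\varepsilon>0$, and assume $k\varepsilon^2\ge C_0\log^2q$. There are sets $\mathcal T,\mathcal T'$ of block sequences of length $k$ for $f$ and $g$, respectively, each of probability at least $1-e^{-ck\varepsilon^2}$, such that

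$$
\|f[\mathbf x]-g[\mathbf y]\|\ge c\varepsilon/\ell\qquad\text{for all }\mathbf x\in\mathcal T,\ \mathbf y\in\mathcal T'.
$$

Describing an alignment by sampled anchors is a known idea (Babai, 1981; Arora et al., 2002; Fischer and Matsliah, 2008). Used at a single scale, it leads here to the condition $k\varepsilon^3\ge C_0\log^2q$. We reach the sharp exponent by decomposing an optimal transport potential across scales, in the spirit of chaining (Dudley, 1967). Each piece is then replaced by a function that depends only on the anchors at its own scale and the preceding one.

The test is a tournament of Scheffé type (Devroye and Lugosi, 2001). Say that $\mathbf x$ *beats* $\mathbf y$ if

$$
\Big\langle \rho^{-1}A-\tfrac12(f[\mathbf x]+g[\mathbf y]),\ \operatorname{sign}(f[\mathbf x]-g[\mathbf y])\Big\rangle>0.\tag{2}
$$

Choose $f$ if some $\mathbf x\in\mathcal T$ beats every $\mathbf y\in\mathcal T'$, and choose $g$ otherwise.

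**Theorem 2 (Error of the test).** Let $f,g\in\mathcal B_q$ satisfy $\delta_1(f,g)\ge\varepsilon>0$, and assume

$$
k\varepsilon^2\ge C\big(\log^2q+\ell^2\rho^{-1}\log q\big).
$$

If $A\sim P_{k,\rho f'}$ for any graphon $f'$ with $\delta_1(f',f)\le c\varepsilon/\ell$, the test chooses $f$ with probability at least $1-e^{-ck\varepsilon^2}$. The corresponding statement holds for $g$.

### 3.3 General graphons

Let $\Delta_q(f)=\inf_{h\in\mathcal B_q}\delta_1(f,h)$ be the error of the best $q$-block approximation.

**Corollary 1 (Inverse counting lemma in edit distance).** Let $f,g$ be any graphons with $\mathrm{TV}(P_{k,f},P_{k,g})\le1/2$. This holds in particular if $|t(R,f)-t(R,g)|\le2^{-k^2}$ for every $k$-node motif $R$. Then

$$
\delta_1(f,g)\le C\inf_{q\ge2}\Big\{\frac{\log q}{\sqrt k}+\log\log(16q)\big(\Delta_q(f)+\Delta_q(g)\big)\Big\}.
$$

For example, let the latent positions have any distributions on $[0,1]^D$. Let both graphons be Hölder in the sup-norm, with exponent $\alpha\in(0,1]$ and constant $L_0\ge1$. A partition into $\lceil(L_0k)^{1/\alpha}\rceil^D$ cubes gives $\Delta_q\le2/k$, and hence

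$$
\delta_1(f,g)\le\frac{CD\log(L_0k)}{\alpha\sqrt k}.
$$

Neither the dimension nor the smoothness affects the power of $k$.

## 4 Exact motif counts and repeated observations

Knowing the moments exactly does not lower the threshold.

**Theorem 3 (Threshold for motif counts).**

1. Let $k\le n$. If two $n$-node graphs $G,H$ have the same number of induced copies of every $k$-node graph, then $\operatorname{ed}(G,H)\le C\log n/\sqrt k$.
2. For every $\tau\in(0,1/2)$ there is $c_\tau>0$ with the following property. For all sufficiently large $n$, there are $n$-node graphs $G,H$ with identical counts of all motifs on at most $c_\tau\log^2n$ nodes and with $\operatorname{ed}(G,H)\ge\delta_1(G,H)\ge1/2-\tau$.

Graphs with equally many edges have $\operatorname{ed}\le1/2$, as a random relabelling shows. So the largest edit distance compatible with equal $k$-node counts tends to $1/2$ when $k/\log^2n\to0$, and to $0$ when $k/\log^2n\to\infty$.

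The graphs in part 2 come from a parity construction in the tradition of Cai et al. (1992). The underlying adjacency rule is, up to complementation, the one used by Pikhurko and Verbitsky (2026), who alter the edges between order $\log n$ fibres. We keep all edges fixed, use order $\log^2n$ fibres, and select nodes within each fibre. A group of $\exp(\Theta(\log^2n))$ automorphisms then hides the selection.

**Corollary 2 (Two-sample testing).** Suppose we observe $N$ independent networks from each of $P_{k,f}$ and $P_{k,g}$, with $f,g\in\mathcal B_q$ unknown. For fixed $\varepsilon\in(0,1/2)$, consider testing $\delta_1(f,g)=0$ against $\delta_1(f,g)\ge\varepsilon$.

1. If $k\ge C\varepsilon^{-2}\log^2q$, there is a test that is uniformly consistent as $N\to\infty$.
2. There is $c_\varepsilon>0$ such that, for large $q$ and $k\le c_\varepsilon\log^2q$, the worst-case type I and type II errors of every test sum to at least one, for every $N$.

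## 5 Network hashing and querying

**Corollary 3.**

1. *(Querying.)* Let $f_1,\dots,f_K\in\mathcal B_q$, and let $k$ and $\varepsilon\in(0,1]$ satisfy the displayed condition of Theorem 2. Suppose a query is drawn from $P_{k,\rho f'}$, where $\delta_1(f',f_j)\le c\varepsilon/\ell$ for some unknown $j$. There is a rule that returns an entry within edit distance $\varepsilon$ of $f_j$ with probability at least $1-Ke^{-ck\varepsilon^2}$.
2. *(Hashing.)* Let $k\ge C\varepsilon^{-2}\log^2n$. There is a random map $h$ from $n$-node graphs to $k$-node graphs, invariant under relabelling its input, such that $\mathbb P\{h(G)=h(H)\}\ge1-k^2\delta_1(G,H)$ for all $G,H$. This probability is at most $2e^{-ck\varepsilon^2}$ whenever $\delta_1(G,H)\ge\varepsilon$.

Thus a random subnetwork with $O(\varepsilon^{-2}(\log^2n+\log K))$ nodes locates its source, up to edit distance $\varepsilon$, in any database of $K$ networks with at most $n$ nodes each.

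## 6 Future work

Three questions remain. The first is whether the factor $\log\log(16q)$ in Theorem 1 is needed at intermediate sparsity. The second concerns exact counts far above the threshold. There Theorem 3 gives $O(\log n/\sqrt k)$, while the examples of Dahan et al. (2026) give order $1/k$, and we have not closed this gap. The third is computational. Our procedures use exhaustive search, and we do not know the best resolution attainable in polynomial time.

---

# Supplementary Material

## S1 Preliminaries

Let $\bar\xi$ be the average of $t$ i.i.d. variables in $[0,1]$ with mean $\mu$. The bounds $\mathbb Ee^{\xi}\le e^{2\mu}$ and $\mathbb Ee^{-\xi}\le e^{-\mu/2}$ give

$$
\mathbb P(\bar\xi>2\mu+a)\le e^{-ta},\qquad\mathbb P(\mu>2\bar\xi+a)\le e^{-ta/2}.\tag{3}
$$

By the averaging argument of Hoeffding (1963, Section 5), these also hold, with $t=\lfloor k/2\rfloor$, for a U-statistic of order two on $k$ observations with kernel in $[0,1]$.

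Let $f,g\in\mathcal B_q$ have disjoint block sets $S,S'$ and weights $\pi,\pi'$. Let $\Pi$ be the set of couplings of $\pi$ and $\pi'$. We write $\mu(\phi)$ for the integral of a function $\phi$ against a measure $\mu$.

For $(x,y)\in S\times S'$, put $\kappa_u(x,y)=f(u,x)$ if $u\in S$, and $\kappa_u(x,y)=g(u,y)$ if $u\in S'$. Each probability measure $\theta$ on $S\times S'$ defines a pseudometric

$$
d_\theta(u,v)=\theta(|\kappa_u-\kappa_v|)\le1\qquad\text{on }S\cup S'.
$$

By the symmetry of $f$ and $g$,

$$
\gamma(d_\theta)=\theta(d_\gamma),\qquad\delta_1(f,g)=\min_{\gamma\in\Pi}\gamma(d_\gamma).\tag{4}
$$

For $a\in(0,1]$, let $\Theta_a$ be the set of empirical measures of $t=\lceil12a^{-1}\log q\rceil$ points of $S\times S'$. Then

$$
\log|\Theta_a|\le2t\log q\le28a^{-1}\log^2q.\tag{5}
$$

**Lemma 1 (Anchors).** For every probability measure $\gamma$ on $S\times S'$, there is $\theta\in\Theta_a$ such that

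$$
d_\gamma\le2d_\theta+a,\qquad d_\theta\le2d_\gamma+a,\qquad\gamma(d_\theta)\le2\gamma(d_\gamma).
$$

*Proof.* Draw the $t$ points independently from $\gamma$. By (3) and a union bound over pairs in $S\cup S'$, one of the first two inequalities fails with probability at most $4q^2e^{-ta/2}\le4q^{-4}\le1/4$. By Markov's inequality, the third fails with probability at most $1/2$. ∎

**Lemma 2.** A symmetric matrix $M$ over a field is determined by any index set $B$ whose rows form a basis of its row space, together with the entries in those rows.

*Proof.* Write $M=ZM_{B\cdot}$. Then $M_{\cdot B}=ZM_{BB}$, and this matrix has rank $|B|$ by symmetry. So $M_{BB}$ is invertible and $M=M_{\cdot B}M_{BB}^{-1}M_{B\cdot}$. ∎

## S2 Proof of Proposition 1

**Step 1: scales.** Let $a=\varepsilon/400$ and $b_j=2^{1-2j-2^j}$. Then $b_0=1$ and

$$
b_{j-1}^2=32\cdot4^{-j}b_j.\tag{6}
$$

If $k\varepsilon^3\ge C_0\log^2q$, put $J=1$. Otherwise, let $J$ be the least $j\ge1$ for which $b_j\le a$ or $b_{j-1}\le1/q$. In both cases $J\le C\ell$.

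Set $a_j=b_j$ for $0\le j<J$, and $a_J=a$. Set $w_j=2^{-j-1}$ for $1\le j<J$, and $w_J=1/2$. The $a_j$ decrease, and $\sum_jw_j\le1$.

**Step 2: test functions.** All functions in this step are fixed before sampling.

Let $\mathcal D_0=\{0\}$ and $\mathcal D_j=\{d_\theta:\theta\in\Theta_{a_j}\}$ for $1\le j\le J$. For each $(d',d'')\in\mathcal D_{j-1}\times\mathcal D_j$, fix one maximizer of $\pi(\psi)-\pi'(\psi)$ among the functions $\psi$ on $S\cup S'$ satisfying

$$
|\psi|\le a_{j-1},\qquad|\psi(u)-\psi(v)|\le2(d'+d'')(u,v)\quad\text{for all }u,v.\tag{7}
$$

Let $\Psi_j$ be the set of these maximizers. By (5), $\log|\Psi_j|\le56a_j^{-1}\log^2q$.

For each $\theta\in\Theta_a$, fix a minimizer $\gamma_\theta$ of $\gamma(d_\theta)$ over $\gamma\in\Pi$. Define $h_\theta:S\to[0,1]$ by

$$
h_\theta(x)=\tfrac12\min_{y\in S'}\{d_{\gamma_\theta}(x,y)+d_\theta(x,y)\}.
$$

**Step 3: typical sequences.** Let $\mathcal T$ consist of the $\mathbf x\in S^k$ whose empirical distribution $p$ satisfies:

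- (T1) $|p(\psi)-\pi(\psi)|\le w_ja$ for all $1\le j\le J$ and $\psi\in\Psi_j$;
- (T2) $\pi(h_\theta)\le2p(h_\theta)+a$ for all $\theta\in\Theta_a$.

Let $\mathcal T'$ consist of the $\mathbf y\in(S')^k$ whose empirical distribution $p'$ satisfies (T1) with $p',\pi'$ in place of $p,\pi$, and also:

- (T3) $\pi'(|g(y,\cdot)-g(y',\cdot)|)\le2p'(|g(y,\cdot)-g(y',\cdot)|)+a$ for all $y,y'\in S'$.

By Hoeffding's inequality, (T1) fails at level $j$ with probability at most $2|\Psi_j|\exp\{-ka^2w_j^2/(2a_{j-1}^2)\}$. If $a_j\ge b_j$, then (6) bounds this by

$$
2\exp\Big\{\frac{56\log^2q-ka^2/256}{b_j}\Big\}\le2\exp\Big\{-\frac{ka^2}{512b_j}\Big\},
$$

because $C_0$ is large. Since $1/b_j\ge8j$, these terms sum to at most $4e^{-ka^2/64}$.

Only the last level can have $a_j<b_j$, and there are two such cases.

- If $J=1$ and $k\varepsilon^3\ge C_0\log^2q$, the failure probability is at most $2\exp\{56a^{-1}\log^2q-ka^2/8\}\le2e^{-ka^2/16}$.
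- If $a_{J-1}\le1/q$, then $|p(\psi)-\pi(\psi)|\le\max_x|p(x)-\pi(x)|$ for all $\psi\in\Psi_J$. The failure probability is at most $2qe^{-ka^2/2}$.

By (3), conditions (T2) and (T3) fail with probabilities at most $|\Theta_a|e^{-ka/2}$ and $q^2e^{-ka/2}$. Both are at most $e^{-ka/4}$. Hence $\mathcal T$ and $\mathcal T'$ each have probability at least $1-e^{-ck\varepsilon^2}$.

**Step 4: a transport bound.** Fix any $\mathbf x\in\mathcal T$ and $\mathbf y\in\mathcal T'$. Let $\hat\gamma$ be the empirical distribution of the pairs $(x_i,y_i)$, whose marginals are $p,p'$. Put

$$
d=d_{\hat\gamma},\qquad\eta=\hat\gamma(d)=\frac1{k^2}\sum_{i,j}|f(x_i,x_j)-g(y_i,y_j)|,\qquad T=\min_{\gamma\in\Pi}\gamma(d).
$$

Let $d_0=0$. For $j\ge1$, let $d_j\in\mathcal D_j$ come from Lemma 1 applied to $\hat\gamma$ at scale $a_j$. For all $j\ge0$, we have $d\le2d_j+a_j$ and $\hat\gamma(d_j)\le2\eta$.

By Kantorovich–Rubinstein duality, $T=\pi(\phi)-\pi'(\phi)$ for some $\phi$ that is 1-Lipschitz for $d$. Define

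$$
\phi_j(u)=\min_{v\in S\cup S'}\{\phi(v)+2d_j(u,v)\}.
$$

Then $\phi_j$ is 2-Lipschitz for $d_j$, and $\phi-a_j\le\phi_j\le\phi$. The function $\phi_0$ is constant.

The increment $\phi_j-\phi_{j-1}$ therefore satisfies (7) for $(d_{j-1},d_j)$. Let $\psi_j\in\Psi_j$ be the maximizer fixed for that pair. By maximality, (T1) and (7),

$$
\begin{aligned}
(\pi-\pi')(\phi_j-\phi_{j-1})&\le\pi(\psi_j)-\pi'(\psi_j)\\
&\le p(\psi_j)-p'(\psi_j)+2w_ja\\
&\le2\hat\gamma(d_{j-1}+d_j)+2w_ja\le8\eta+2w_ja.
\end{aligned}
$$

Summing over $j$ and using $0\le\phi-\phi_J\le a$, we obtain

$$
T\le8J\eta+3a.\tag{8}
$$

**Step 5: from transport to edit distance.** In $T$, one endpoint of each pair is still drawn from $\hat\gamma$. We now replace it by a population coupling.

Write $d_J=d_\theta$ with $\theta\in\Theta_a$, and let $\gamma=\gamma_\theta$. Lemma 1 and the minimality of $\gamma$ give $\gamma(d_\theta)\le2T+a$. By (4),

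$$
\hat\gamma(d_\gamma)=\gamma(d)\le2\gamma(d_\theta)+a\le4T+3a.
$$

The definition of $h_\theta$ gives $2p(h_\theta)\le\hat\gamma(d_\gamma+d_\theta)$. Condition (T2) then yields

$$
\pi(h_\theta)\le4T+4a+2\eta.
$$

On $S'\times S'$, the pseudometrics $d_\gamma$ and $d$ depend only on $\pi'$ and $p'$, respectively. There (T3) gives $d_\gamma\le2d+a\le4d_\theta+3a$.

Given $(x,y)\in S\times S'$, let $y'$ attain the minimum in $h_\theta(x)$. By the triangle inequality,

$$
\begin{aligned}
d_\gamma(x,y)&\le d_\gamma(x,y')+4d_\theta(x,y')+4d_\theta(x,y)+3a\\
&\le8h_\theta(x)+4d_\theta(x,y)+3a.
\end{aligned}
$$

Integrating against $\gamma$ and applying (8),

$$
\varepsilon\le\gamma(d_\gamma)\le40T+39a+16\eta\le159a+336J\eta.
$$

Since $a=\varepsilon/400$, this gives $\eta\ge\varepsilon/(600J)$.

Finally, removing the diagonal gives $\|f[\mathbf x]-g[\mathbf y]\|\ge\eta-1/k$. We have $\varepsilon J\le C\varepsilon\log\log(16/\varepsilon)\le C$, and $k\varepsilon^2$ is large. Hence $1/k\le\varepsilon/(1200J)$, which completes the proof. ∎

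## S3 Proof of Theorem 2

By Proposition 1, there is an absolute constant $c_1>0$ such that $\tau=c_1\varepsilon/\ell$ satisfies $\|f[\mathbf x]-g[\mathbf y]\|\ge6\tau$ on $\mathcal T\times\mathcal T'$.

Suppose $\delta_1(f',f)\le\tau/5$. Draw i.i.d. pairs $(X_i',X_i)$ from a coupling of cost at most $\tau/4$, and generate $A$ from $\rho f'[\mathbf X']$. Consider three events.

1. The event $\mathbf X\in\mathcal T$ fails with probability at most $e^{-ck\varepsilon^2}$.
2. The event $\|f'[\mathbf X']-f[\mathbf X]\|\le\tau$ fails with probability at most $e^{-\lfloor k/2\rfloor\tau/2}\le e^{-ck\varepsilon^2}$. This follows from (3) for U-statistics and $\varepsilon\ell\le C$.
3. The third event is that $|\langle\rho^{-1}A-f'[\mathbf X'],\operatorname{sign}(f[\mathbf X]-g[\mathbf y])\rangle|\le\tau$ for every $\mathbf y\in(S')^k$. Condition on the latent positions. Bernstein's inequality and a union bound give failure probability at most $2q^k\exp\{-\binom k2\rho\tau^2/3\}$. The hypothesis ensures $k\rho\tau^2\ge24\log q$, so this is at most $2q^{-k}$.

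On these events, the left side of (2) at $\mathbf x=\mathbf X$ is at least $3\tau-\tau-\tau>0$ for every $\mathbf y\in\mathcal T'$. The test therefore chooses $f$.

If the true graphon is within $\tau/5$ of $g$, the same argument produces $\mathbf Y\in\mathcal T'$ for which the left side of (2) is at most $-\tau$ for every $\mathbf x\in\mathcal T$. The test then chooses $g$. Constant prefactors are absorbed by decreasing $c$, since $k\varepsilon^2$ is large. ∎

## S4 A family of models with many symmetries

Vectors and matrices in this section are over $\mathbb F_2$.

**Lemma 3.** Fix integers $\nu,\Lambda\ge1$. There is $c_0=c_0(\nu,\Lambda)>0$ such that the following holds for all large $D$, with $L=\Lambda D^2$ and $m=\lfloor c_0D^2\rfloor$. There are vectors $u_1,\dots,u_L\in\mathbb F_2^D$ and $\nu\times D$ matrices $\beta_1,\dots,\beta_L$ of rank $\nu$ such that:

- (a) $|L^{-1}\sum_j(-1)^{u_j\cdot v}|\le2D^{-1/2}$ for every $v\ne0$;
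- (b) for $i\ne i'$, the vector $u_i+u_{i'}$ lies in the row space of no $\beta_j$;
- (c) if $M$ is a uniformly random symmetric $D\times D$ matrix, then any $m$ of the vectors $\beta_iMu_i$ are independent and uniform on $\mathbb F_2^\nu$.

*Proof.* Choose all entries of the $u_i$ and $\beta_i$ independently and uniformly. By Hoeffding's inequality, (a) fails with probability at most $2^{D+1}e^{-2D}$. The rank condition or (b) fails with probability at most $(L+L^3)2^{\nu-D}$.

If (c) fails, there is $\xi\in(\mathbb F_2^\nu)^L$ with $j$ nonzero coordinates, $1\le j\le m$, such that $\sum_i\xi_i^{\mathsf T}\beta_iMu_i=0$ for every symmetric $M$. When $\xi_i\ne0$, the vector $\xi_i^{\mathsf T}\beta_i$ is uniform. So for fixed $\xi$, this event has probability

$$
\mathbb E_{\beta,u}\mathbb E_M(-1)^{\sum_i\xi_i^{\mathsf T}\beta_iMu_i}=\mathbb E_M2^{-j\operatorname{rank}M}.
$$

By Lemma 2, a basis of $r\le D/2$ rows forces the remaining $\binom{D-r+1}2\ge D^2/8$ free entries of $M$. Thus $\mathbb P(\operatorname{rank}M\le D/2)\le2^{D-D^2/8}$. Summing over $\xi$, the probability that (c) fails is at most

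$$
\sum_{j=1}^m\binom Lj2^{\nu j}\big(2^{-jD/2}+2^{D-D^2/8}\big)
\le(1+2^{\nu-D/2})^L-1+(e2^\nu\Lambda/c_0)^{c_0D^2}2^{D-D^2/8}.
$$

Choose $c_0\le1$ with $(e2^\nu\Lambda/c_0)^{c_0}\le2^{1/16}$. All the failure probabilities then tend to zero. ∎

Let $\Omega=\{1,\dots,L\}\times\mathbb F_2^D$, so that $\log|\Omega|\le D$ for large $D$. We call $\{i\}\times\mathbb F_2^D$ the $i$th *fibre*. Define a graph on $\Omega$ by

$$
\omega\big((i,v),(j,w)\big)=u_i\cdot w+u_j\cdot v\in\{0,1\},
$$

and put $\chi=(-1)^\omega$. The function $\omega$ is symmetric and vanishes on the diagonal. For $s\in(\mathbb F_2^\nu)^L$, let

$$
V_s=\{(i,v):\beta_iv=s_i\}.
$$

This set contains a fraction $2^{-\nu}$ of each fibre. We need two properties.

*Symmetry.* For symmetric $M$, the map $(i,v)\mapsto(i,v+Mu_i)$ preserves $\omega$, because $u_i\cdot Mu_j+u_j\cdot Mu_i=0$. It sends $V_s$ to $V_{s^M}$, where $s^M_i=s_i+\beta_iMu_i$. By (c), for uniform $M$, any $m$ coordinates of $s^M$ have a joint law that does not depend on $s$.

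*Near orthogonality.* For every $s$ and all distinct $x,x'\in\Omega$,

$$
\Big|\frac1{|V_s|}\sum_{z\in V_s}\chi(x,z)\chi(x',z)\Big|\le2D^{-1/2}.\tag{9}
$$

To see this, write $x=(i,v)$ and $x'=(i',v')$. The summand at $z=(j,w)$ is $(-1)^{(u_i+u_{i'})\cdot w+u_j\cdot(v+v')}$. If $i\ne i'$, it sums to zero over each coset $\{w:\beta_jw=s_j\}$, by (b). If $i=i'$, apply (a).

## S5 Proof of Theorem 1

**Upper bound.** Let $\varepsilon$ be the stated upper bound with a large constant $C$. We may assume $\varepsilon\le1$. Theorem 2 shows that $\delta_1(f,g)\ge\varepsilon$ implies total variation at least $1-2e^{-ck\varepsilon^2}>1/2$.

If $(k\rho)^3\log q\le k^2$, then $\varepsilon\ge C\sqrt{\log q/(k\rho)}$ already implies $k\varepsilon^3\ge C_0\log^2q$. In that case $\ell=1$, and the factor $\log\log(16q)$ is not needed.

For the lower bound, it suffices to treat the two terms separately.

**The term $\sqrt{\log q/(k\rho)}$.** We use a second moment argument, as Banks et al. (2016) do for a fixed number of blocks. Let $D=\lfloor\log_2q\rfloor-1$. On the uniform space $\mathbb F_2^D\times\{\pm1\}$, put

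$$
H\big((x,\sigma),(y,\sigma')\big)=\sigma\sigma'(-1)^{x\cdot y}.
$$

For $\varepsilon\in(0,1]$, take $f\equiv1/2$ and $g=(1+\varepsilon H)/2$. Then $\delta_1(f,g)=\varepsilon/2$. With $\lambda=\rho\varepsilon^2/(2-\rho)\le1$, expanding the likelihood ratio gives

$$
1+\chi^2(P_{k,\rho g}\,\|\,P_{k,\rho f})=\sum_R\lambda^{|E(R)|}t(R,H)^2.
$$

Here $\chi^2$ is the chi-square divergence, and $R$ ranges over graphs on $\{1,\dots,k\}$.

The signs $\sigma$ make $t(R,H)$ vanish unless all degrees of $R$ are even. For such $R$, we have $t(R,H)=(\mathbb E_z(-1)^{Q(z)})^D$, where $Q(z)=\sum_{ij\in E(R)}z_iz_j$ and $z$ is uniform on $\mathbb F_2^k$. If the adjacency matrix $A_R$ has rank $r$ over $\mathbb F_2$, then

$$
\big(\mathbb E_z(-1)^{Q(z)}\big)^2=\mathbb E_{w}\big[(-1)^{Q(w)}\mathbb E_z(-1)^{z\cdot A_Rw}\big]\le\mathbb P(A_Rw=0)=2^{-r}.
$$

Thus $t(R,H)^2\le2^{-Dr}$.

Let $\Sigma_r$ be the sum of $\lambda^{|E(R)|}$ over graphs of rank $r\ge1$ with even degrees. Such a graph with $v$ non-isolated nodes has at least $v$ edges. By Lemma 2, it is determined by those nodes, a subset $B$ of $r$ of them, and the set $E_B$ of edges meeting $B$. The set $E_B$ is chosen from at most $vr$ pairs.

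For $\mu=\max\{\lambda,1/r\}$, we have $\lambda^{|E(R)|}\le(\lambda/\mu)^v\mu^{|E_B|}$. Consequently,

$$
\Sigma_r\le\sum_v\binom kv2^v(\lambda/\mu)^v(1+\mu)^{vr}\le\big(1+2\lambda e^{\mu r}/\mu\big)^k\le e^{6k\lambda r}.
$$

In the last step, the base is $1+2e\lambda r$ if $\lambda r\le1$, and at most $3e^{\lambda r}$ otherwise.

A graph with an edge has rank at least two. If $D\ge2$ and $k\lambda\le D\log2/12$, the divergence is therefore at most $\sum_{r\ge2}2^{-Dr/2}\le1/2$.

If $D<2$, use instead that a graph with even degrees is an edge-disjoint union of cycles. For $k\lambda\le1/2$, this bounds the divergence by $\exp\{\sum_{j\ge3}(k\lambda)^j/(2j)\}-1\le1$.

In both cases, $\varepsilon=\min\{1,c\sqrt{\log q/(k\rho)}\}$ gives total variation at most $1/2$.

**The term $\log q/\sqrt k$.** For bounded $q$, this follows from the preceding bound. For large $q$, use Section S4 with $\nu=1$, $\Lambda=2400$ and the largest $D$ for which $|\Omega|\le q$. Then $D\asymp\log q$. For $\varepsilon\in(0,1]$, let $f_s$ be the graphon $\omega$ with weights

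$$
\pi_s=(1-\varepsilon)\operatorname{Unif}(\Omega)+\varepsilon\operatorname{Unif}(V_s).
$$

We first show that all the $f_s$ have similar $k$-node laws. By symmetry, $P_{k,\rho f_s}$ is unchanged when $s$ is replaced by $s^M$ for uniform $M$. Condition on the fibre of each sampled node, and let $k_i$ be the number of nodes in fibre $i$.

The positions in fibre $i$ have two possible joint laws, according to the bit $s_i^M$. Their Hellinger affinity is $(1-\varepsilon^2)^{k_i/2}$, so their total variation $r_i$ is at most $\sqrt{1-(1-\varepsilon^2)^{k_i}}\le\varepsilon\sqrt{k_i}$.

We may therefore generate the positions as follows. Independently for each $i$, declare fibre $i$ *exposed* with probability $r_i$. An unexposed fibre uses a law that does not depend on $s_i^M$, and an exposed fibre uses a law that does. Given that at most $m$ fibres are exposed, Lemma 3(c) shows that the resulting law does not depend on $s$. Markov's inequality and $\sum_i\sqrt{k_i}\le\sqrt{kL}$ give

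$$
\mathrm{TV}(P_{k,\rho f_0},P_{k,\rho f_s})\le\varepsilon\sqrt{kL}/m.
$$

This is at most $1/2$ for $\varepsilon=\min\{1,cD/\sqrt k\}$.

It remains to find $s$ with $\delta_1(f_0,f_s)>\varepsilon/250$. Suppose that $s$ fails this inequality, and let $\gamma$ be an optimal coupling. Apply Lemma 1 to two copies of $\Omega$, with $a=1/10$, to obtain $\theta$.

Each $\pi_s$ is a mixture of uniform measures on sets $V_{s'}$. By (9), distinct points of the same copy have $d_\gamma\ge0.4$ for large $D$, and hence $d_\theta\ge0.15$. The pairs $(x,y)$ with $d_\theta(x,y)<0.075$ thus form a partial matching between the copies. This matching depends only on $\theta$. Extend it, by a fixed rule, to a bijection $\sigma_\theta$.

The $\gamma$-mass outside the matching is at most $\gamma(d_\theta)/0.075\le27\gamma(d_\gamma)\le\varepsilon/8$. So $\pi_s$ is within total variation $\varepsilon/8$ of the image of $\pi_0$ under $\sigma_\theta$.

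Now $\mathrm{TV}(\pi_s,\pi_{s'})$ equals $\varepsilon/L$ times the Hamming distance between $s$ and $s'$. All $s$ that yield the same $\theta$ therefore lie in one Hamming ball of radius $L/4$, which has at most $2^Le^{-L/8}$ points. By (5), the number of failing $s$ is at most

$$
e^{280D^2}\cdot2^Le^{-300D^2}<2^L.
$$

Hence a suitable $s$ exists. ∎

## S6 Proof of Theorem 3

Part 1 follows from Theorem 1 with $q=n$ and $\rho=1$, together with (1).

For part 2, use Section S4 with $2^\nu\ge16\tau^{-3}$ and a constant $\Lambda=\Lambda(\tau)$ chosen below. Let $G_s$ be the graph induced by $\omega$ on $V_s$.

A sample of $m$ nodes meets at most $m$ fibres, and the law of their fibre labels does not depend on $s$. Replacing $G_s$ by the isomorphic graph $G_{s^M}$ for uniform $M$, we see from Lemma 3(c) that $P_{m,G_s}$ is the same for all $s$.

We claim that some $s$ has $\delta_1(G_0,G_s)>1/2-\tau$. For a probability measure $\theta$ on $\Omega^2$, put

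$$
c_\theta(x,y)=\int\chi(x,x')\chi(y,y')\,d\theta(x',y').
$$

Suppose $\delta_1(G_0,G_s)\le1/2-\tau$, with optimal coupling $\gamma$. Then $\gamma(c_\gamma)\ge2\tau$. Since $c_\gamma\le1$, it follows that $\gamma\{c_\gamma\ge\tau\}\ge\tau$.

Sample $t=\lceil C\tau^{-4}D\rceil$ points from $\gamma$. For large $D$, Hoeffding's inequality, (9) and a union bound show that, with positive probability, their empirical measure $\theta$ satisfies

$$
\max_{x,y}|c_\theta(x,y)-c_\gamma(x,y)|\le\frac\tau2,\qquad
\max_{y\ne y'}\Big|\int\chi(y,z)\chi(y',z)\,d\theta(x',z)\Big|\le\frac{\tau^2}8.
$$

Fix such a $\theta$, and define

$$
Y_\theta=\{y\in\Omega:c_\theta(x,y)\ge\tau/2\text{ for some }x\in V_0\}.
$$

This set depends only on $\theta$. By the first inequality, it contains at least a fraction $\tau$ of $V_s$.

If $r$ different points $y$ satisfy $c_\theta(x,y)\ge\tau/2$ for one $x$, then Cauchy–Schwarz and the second inequality give $(r\tau/2)^2\le r+r^2\tau^2/8$. So $r\le8/\tau^2$, and

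$$
|Y_\theta|\le8\tau^{-2}2^{-\nu}|\Omega|\le\tfrac\tau2|\Omega|.
$$

Now fix any $Y\subseteq\Omega$ with $|Y|\le\tau|\Omega|/2$, and let $s$ be uniform. The ratio $|V_s\cap Y|/|V_s|$ is an average of $L$ independent variables in $[0,1]$, and its mean is at most $\tau/2$. It reaches $\tau$ with probability at most $e^{-\Lambda\tau^2D^2/2}$.

There are at most $|\Omega|^{2t}\le e^{C\tau^{-4}D^2}$ possible $\theta$. If $\Lambda$ is a sufficiently large multiple of $\tau^{-6}$, a union bound proves the claim.

Given a large $n$, take the largest $D$ with $|\Omega|\le\sqrt n$, so that $D\asymp\log n$. In $G_0$ and $G_s$, replace every node by $\lfloor n/|V_0|\rfloor$ pairwise non-adjacent copies. This changes neither the sampling laws nor $\delta_1$. Then add the same number of isolated nodes, fewer than $\sqrt n$, to both graphs to reach $n$ nodes. The $m$-node laws remain equal, and $\delta_1$ changes by $O(n^{-1/2})$. Running the argument with $\tau/2$ in place of $\tau$ completes the proof. ∎

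## S7 Proofs of the corollaries

**Corollary 1.** By inclusion–exclusion, the moment condition gives total variation at most $\frac12\cdot3^{\binom k2}2^{-k^2}\le\frac12$.

Fix $q$, and choose $f_0,g_0\in\mathcal B_q$ within $\Delta_q(f)+1/k$ of $f$ and $\Delta_q(g)+1/k$ of $g$. Suppose $\varepsilon=\delta_1(f_0,g_0)$ exceeds a large constant times the expression in braces. Then Theorem 2 applies to $f_0,g_0$ with $\rho=1$, and $f,g$ lie in the permitted neighbourhoods. This forces $\mathrm{TV}(P_{k,f},P_{k,g})>1/2$, a contradiction. The triangle inequality gives the result. ∎

**Corollary 2.** For part 1, the two laws coincide under the null hypothesis. Under the alternative, Theorem 1 puts them at total variation more than $1/2$. Reject when the two empirical laws differ by more than $1/4$. The sample space is finite, so this test is uniformly consistent.

For part 2, take $G,H$ from Theorem 3 with $n=q$ and $\tau=1/2-\varepsilon$. The null pair $(G,G)$ and the alternative pair $(G,H)$ generate identically distributed data. ∎

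**Corollary 3.** For querying, run the test of Theorem 2 on every pair of entries at distance at least $\varepsilon$, and return an entry that loses no test. With the stated probability, $f_j$ wins all its tests. It is then eligible, and every entry at distance at least $\varepsilon$ from it is excluded.

For hashing, we use correlated sampling (Kleinberg and Tardos, 2002). Draw one shared sequence of independent pairs $(R_i,U_i)$, where $R_i$ is a uniform labelled $k$-node graph and $U_i$ is independently uniform on $[0,1]$. Let $h(G)$ be the first $R_i$ with $U_i\le P_{k,G}(R_i)$. Then $h(G)\sim P_{k,G}$.

Write $\zeta=\mathrm{TV}(P_{k,G},P_{k,H})$. Both graphs accept the same index with probability $(1-\zeta)/(1+\zeta)$. The collision probability therefore lies between $1-2\zeta$ and $1-\zeta$. Sampling from an optimal coupling gives $\zeta\le\binom k2\delta_1(G,H)$. When $\delta_1(G,H)\ge\varepsilon$, Theorem 2 gives $\zeta\ge1-2e^{-ck\varepsilon^2}$. ∎
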